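\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{theoremL}{Theorem}
\renewcommand{\thetheoremL}{\Alph{theoremL}}

\def\s{\sigma}
\def\r{\rho}
\def\ve{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\M{\mathcal{M}}
\def\D{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\cN{\mathcal{N}}
\def\F{\mathbb{F}}
\def\fr{\mathfrak{r}}
\def\fs{\mathfrak{s}}
\def\fn{\mathfrak{n}}
\def\fm{\mathfrak{m}}
\def\G{\widehat{G}}
\def\dn{^{\downarrow}}
\def\up{^{\uparrow}}
\def\pf{{\it Proof.} }
\def\done{$\blacktriangle$\medskip}

\begin{document}

\begin{center}
{\Large\bf The general Burnside problem\\ for residually finite Moufang loops}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
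We reduce the general Burnside problem for residually finite Moufang loops to the same problem for groups.
As an application, we prove that every periodic profinite Moufang loop is locally finite.
\end{abstract}

\section{Introduction}

The general Burnside problem asks whether a finitely generated periodic group is finite. The examples of
Golod \cite{gol} and Grigorchuk \cite{gri} show that it need not be, even if it is residually finite. On
the other hand, Zelmanov \cite{z_comp}, building on work of Wilson \cite{wil}, solved Platonov's problem
by proving that periodic profinite groups are locally finite. For Moufang loops, the results known to us
assume a bound on the exponent. The restricted Burnside problem was solved for prime exponent by Grishkov
\cite{gr} and Nagy \cite{nag}, and for exponent $p^n$, $p>3$, by Grishkov, Sabinina and Zelmanov
\cite{gsz}.

Without such a bound, there are nonassociative counterexamples. The Chein double of a Golod or Grigorchuk
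group is an infinite finitely generated periodic residually finite Moufang loop, and none of its quotients
is an infinite group. It does, however, contain the original group as a subloop of index $2$. Our main
result says that a group is responsible for every counterexample.

\begin{theoremL}\label{tha}
Let $M$ be an infinite finitely generated periodic residually finite Moufang loop. Then some loop isotopic
to $M$ has a normal subloop of finite index that maps onto a residually finite group which is not locally
finite.
\end{theoremL}

The same proof settles Platonov's problem for Moufang loops.

\begin{theoremL}\label{thb}
Every periodic profinite Moufang loop is locally finite.
\end{theoremL}

In particular, the restricted Burnside problem has a positive solution for every exponent
(Corollary \ref{rbp}).

Our approach is the one that Grishkov and Zavarnitsine used for Sylow's theorem \cite{gz}. The loop is
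replaced by a group with triality, and the minimal normal $S$-subgroups of that group are examined through
$S$-simple groups and triality modules. Here we study all triality modules at once, by means of one
associative algebra. The central auxiliary fact is Proposition \ref{kle}, which plays the part of
Kleinfeld's theorem \cite{kl} that fourth powers of commutators in an alternative ring are nuclear. It
provides a polynomial identity whenever large group quotients are absent, and so replaces the bound on the
exponent. We then need to apply Zelmanov's theorem on Lie algebras with an identity. For $p>3$ we follow
\cite{gsz}, while $p=2$ and $p=3$ require different arguments. The passage from pro-$p$ to profinite
groups is in the spirit of \cite{hh,wil}. It depends on the classification of finite simple groups through
\cite{lie}.

We expect that every finitely generated periodic residually finite Moufang loop has a subgroup of finite
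index, but we do not prove this. Nor do our methods reach loops that are not residually finite. In
particular, they do not decide whether all Moufang loops of exponent $4$ or $6$ are locally finite.

\section{Preliminaries}

We write $x^y=y^{-1}xy$. The symbol $[x,y]$ means $x^{-1}x^y$ in a group and $xy-yx$ in an associative
algebra. A profinite loop is an inverse limit of finite loops. Subgroups formed from closed subgroups of a
profinite group are understood to be closed. For Moufang loops we refer to \cite{bru}. The following
theorems will be used.

\medskip
(Z) \cite[Theorem 1.1]{z_id} {\it If a Lie algebra satisfies a polynomial identity and has a finite
generating set all of whose iterated commutators (including the generators) are ad-nilpotent, then it is
nilpotent.}

(KZ) \cite{kz} {\it A Lie algebra over any field is nilpotent if it is generated by finitely many elements
$s$ such that $[y,s,s]=[y,s,z,s]=0$ for all $y,z$.}

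(R) \cite{reg} {\it For any two nonzero multilinear associative identities there is a third that holds in
the tensor product of any two algebras satisfying them.}

(F) (Filippov; see \cite[Section 5]{gsz}) {\it In characteristic $p>3$, a finitely generated solvable
Malcev algebra is nilpotent if its Lie homomorphic images are. The central closure of a prime non-Lie
Malcev algebra is a simple $7$-dimensional algebra.}
\medskip

An element $s$ of a Lie subalgebra $\cL$ of an associative algebra will be called a {\it sandwich} of
$\cL$ if $s^2=0$ and $s\cL s=0$. A subset is {\it locally nilpotent} if each of its finite subsets
generates a nilpotent associative algebra.

\begin{lemma}\label{alg}
Let $A=\bigoplus_{i\geqslant0}A_i$ be a finitely generated graded associative algebra with
$\dim A_0<\infty$, and let $\cL\subseteq A_{>0}$ be a Lie subalgebra.

(i) If $\cL$ satisfies a polynomial identity and is spanned by a set of nilpotent elements closed under
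commutators, then $\cL$ is locally nilpotent.

(ii) The span of the sandwiches of $\cL$ is locally nilpotent.

(iii) If $\cS\subseteq A_{>0}$ is a locally nilpotent graded subspace and $\cS A$ has finite codimension,
then $\dim A<\infty$.
\end{lemma}

\pf Sandwiches satisfy the conditions of (KZ), and the commutator of two sandwiches is a sandwich. So, in
both (i) and (ii), finitely many elements of the spanning set generate a finite-dimensional Lie algebra
with a basis of nilpotent elements. By the Poincar\'e--Birkhoff--Witt theorem, they generate a
finite-dimensional associative subalgebra of $A_{>0}$, which must be nilpotent.

In (iii), let $A_{>b}\subseteq\cS A$. Since $A_{>b}$ is a finitely generated right ideal, it lies in $XA$
for a finite set $X$ of homogeneous elements of $\cS$. For each $k$, iteration gives $A_i\subseteq X^kA$
for all large $i$, and $X^k=0$ for some $k$. \done

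\section{Groups with triality}

Let $S=\la\r,\s\ra\cong S_3$, with $\r^3=\s^2=1$, act on a group $G$. Put $\G=G\rtimes S$ and
$M=\M(G)=\{[g,\s]\mid g\in G\}$. Then $G$ is a {\it group with triality} if $xx^\r x^{\r^2}=1$ for all
$x\in M$. In this case $M$ is a Moufang loop under
$$x.y=x^{-\r}yx^{-\r^2}=y^{-\r^2}xy^{-\r}.$$
The following facts can be found in \cite{dor,gz_tri} and \cite[Section 3]{gz}. For $x\in M$, we have
$x^\s=x^{-1}$, the elements $x,x^\r,x^{\r^2}$ commute, and powers of $x$ in $M$ and in $G$ agree. If
$X\subseteq M$, then $Q=\la X\cup X^\r\ra$ is $S$-invariant, $Q=[Q,S]$, and $\M(Q)$ is the subloop
generated by $X$. Doro's group $\D(M)$ is functorial in $M$ and maps onto every $G=[G,S]$ with
$\M(G)\cong M$. It is finite, or a finite $p$-group, if $M$ is finite, or a finite $p$-loop. If $G=[G,S]$,
the largest normal subgroup $Z_S(G)$ centralized by $S$ is central, and $G/Z_S(G)$ depends only on $M$.

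For $x\in M$, put $T_x=x^\r x^{-\r^2}$. This element commutes with $\s$, and $T_{x^k}=T_x^k$. Note also
that $[x^\r,\s]=x$.

The conjugates of $\s$ in $\G$ will be called {\it reflections}. They have three {\it colours}, according
to their images in $S$. The triality identity says that the product of two reflections of different colours
has order $3$. Two such reflections thus generate a subgroup $S'\cong S_3$, which we call a {\it frame}. The
group $G$ has triality with respect to every frame $S'$, and the resulting loop $\M(G,S')$ is isotopic to
$M$ (see \cite{hn}). A subgroup of $G$ is {\it $S$-normal} if it is normal in $\G$.

\begin{lemma}\label{quot}
If $K$ is $S$-normal and $S'$ is a frame containing $\s$, then the group $[K,S']/[K,\s]$ is a homomorphic
image of the loop $\M(K,S')$.
\end{lemma}

\pf We may assume $S'=S$. For $x,y\in\M(K)$, we have $(x.y)^\r=x^{-\r^2}y^\r x^{-1}\equiv x^\r y^\r$ modulo
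$[K,\s]$. The image of $\M(K)^\r$ is therefore a subgroup, and it generates the quotient. \done

We say that $(G,G_0)$ is a {\it periodic pair} if $G$ is a profinite group with triality, $G_0$ is a dense
subgroup generated by $x_1,x_1^\r,\ldots,x_m,x_m^\r$ with $x_i\in\M(G)$, and the loop $M_0=\M(G_0)$ is
periodic. Then $\G$ is topologically generated by $m+2$ reflections. Theorems \ref{tha} and \ref{thb} will
follow from the next statement.

\begin{theorem}\label{main}
Let $(G,G_0)$ be a periodic pair. Suppose that, for every open $S$-normal subgroup $K$ and every frame $S'$
of $\G_0$ containing $\s$, the image of $[K\cap G_0,S']$ in $K/[K,\s]$ is locally finite. Then $G$ is
finite.
\end{theorem}

\begin{lemma}\label{open}
Under the hypotheses of Theorem \ref{main}, let $K$ be open and $S$-normal. Then $K/K'$ is finite, and
$[K,\tau]$ is open for every reflection $\tau$.
\end{lemma}

\pf Put $K_0=K\cap G_0$. Let $K^*$ be the product of the normal subgroups $[K_0,\tau]$ of $K_0$, where
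$\tau$ runs over the reflections of $\G_0$. Then $K_0/K^*$ is central in $G_0/K^*$. By Schur's theorem,
$G_0/K^*$ has a finite derived subgroup. Being generated by finitely many elements of finite order, it is
finite. Hence $K^*$ is finitely generated. As it is generated by conjugates of elements of $M_0$, its
abelianization is finite, and so is $K/K'$.

Every reflection of the colour of $\s$ is a product of reflections of the other two colours. So $K^*$ is
the product of the subgroups $[K_0,\tau]$ for which $\la\s,\tau\ra$ is a frame. Their images in $K/[K,\s]$
are locally finite by hypothesis. The image of $K^*$ is thus locally finite and finitely generated, hence
finite. Therefore $[K,\s]$ is open, and so are its conjugates. \done

Fix a prime $p$. The {\it triality algebra} $R=R(G)$ is the quotient of $\F_p\G$ by the ideal generated by
the elements $\sum_{s\in S'}{\rm sgn}(s)s$, for all frames $S'$. By the triality identity, every elementary
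abelian $p$-section of $G$ that is normal in $\G$ is an $R$-module. Let $\fr$ be the ideal of $R$ generated
by all $g-1$, $g\in G$. Write $e_\tau=1-\tau$. If $\tau,\tau',\tau''$ are the reflections of a frame, then
\begin{equation}\label{tl}
e_\tau e_{\tau'}e_\tau=e_\tau=e_\tau\tau'e_\tau,\qquad e_\tau(\tau'+\tau'')=e_\tau=(e_{\tau'}+e_{\tau''})e_\tau .
\end{equation}

\section{An identity for triality modules}

Let $\Phi$ be the free group on $X,Y$. Expand $f\in\F_p\Phi$ as a power series in $X-1$ and $Y-1$. We call
$f$ {\it admissible} if its lowest term is homogeneous in each variable and the full linearization
$\tilde f$ of this term is a nonzero Lie polynomial.

\begin{pro}\label{kle}
There is an admissible $f$ with the following property. Let $G$ be any group with triality, and let $W$ be
the largest $S$-normal subgroup contained in $\la z^2\mid z\in\M(G)\ra$. Then
$$f(T_x,T_y)\,R\,(w-1)=0\qquad\text{for all }x,y\in\M(G),\ w\in W.$$
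\end{pro}

\pf {\it Step 1.} The subloop $H$ generated by $x,y$ is a group. Put $G_H=\la H\cup H^\r\ra$ and
$Z=Z_S(G_H)$. If $S$ permutes the factors of $H^3$, then $[H^3,S]$ is a group with triality with loop $H$
and derived subgroup $(H')^3$. So $G_H/Z$ is a quotient of $[H^3,S]$. Let $\s_i\in S$ be the reflection
fixing the $i$th factor, with $\s_3=\s$, and put $e_i=1-\s_i$. Let $C_i$ be the preimage in $G_H$ of the
image of the $i$th copy of $H'$. Since $Z$ is central and $[C_i,C_j]$, $[C_i,\s_i]$ lie in $Z$ for
$i\ne j$, the subgroups $C_i'$ commute pairwise and $\s_i$ centralizes $C_i'$. Moreover,
$G_H'''\leqslant C_1''C_2''C_3''$.

Put $\widetilde K=C_3'$ and $K=C_3''$. For $u\in\F_p\widetilde K$, let $u_i\in R$ be its $S$-conjugate that
comes from $\F_pC_i'$. For $k\in\widetilde K$, the elements $k_3$ and $\mu_k=k_1k_2$ commute with $\s$.

{\it Step 2.} By (\ref{tl}),
$$e_3k_1e_3=e_3\s_2k_1e_3+e_3k_1\s_1e_3=k_3e_3+\mu_ke_3k_2^{-1}\s_1e_3=t_ke_3,\qquad t_k=k_3+\mu_kk_3^{-1}.$$
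We compute for a moment in the centralizer of $\s$ in $R$, modulo the annihilator of $e_3$. There $t_k$ and
$\mu_k$ commute with $C_3'$. For $u=\sum c_kk_3$, put $\bar u=\sum c_k\mu_kk_3^{-1}$. Both $u+\bar u$ and
$$\bar uu=\sum_kc_k^2\mu_k+\sum_{\{k,l\},\,k\ne l}c_kc_l\mu_lt_{l^{-1}k}$$
commute with $C_3'$. From $u^2=(u+\bar u)u-\bar uu$ we obtain $[[u^2,v],[u,v]]=0$ for all
$u,v\in\F_pC_3'$.

Let $\fn$ be the ideal of $\F_pK$ generated by the values of the full linearization of this identity. For
$n\in\fn$, we have $n_3\s=n_3$. Conjugating by $k_1$, $k\in\widetilde K$, gives $n_3k_1=n_3k_2$. As $C_1'$
and $C_2'$ commute, it follows that $n_3k_1l_1=n_3l_1k_1$. Using $S$-symmetry, we conclude that
\begin{equation}\label{nuc}
n_ie_i=0,\qquad n_ia_j=n_i\qquad(n\in\fn,\ a\in K,\ i\ne j).
\end{equation}

{\it Step 3.} Let $\tau$ be any reflection of $\G$ of the colour of $\s$. Take $n\in\fn$, $a\in K$, and
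$\{j,j'\}=\{1,2\}$. By (\ref{tl}), $e_ja_3e_\tau a_3^{-1}e_j=e_j$, and by (\ref{nuc}),
$n_3e_ja_3=(na)_3-n_3\s_j$. Hence
$$\big((na)_3-n_3\s_j\big)e_\tau a_3^{-1}e_j=n_3e_j .$$
Multiply on the right by $e_3a_3$ and sum over $j$. Since $(e_1+e_2)e_3=e_3$ and $n_3e_3=0$, the result is
\begin{equation}\label{fun}
(na)_3e_\tau e_3=\sum_jn_3\s_je_\tau\big(e_3-\s_ja_{j'}^{-1}a_3e_3\big).
\end{equation}

Put $B=\F_pK/\fn$, and let $\fm$ be the kernel of the homomorphism $\F_pK\to B^{\rm op}\otimes B$ given by
$a\mapsto a^{-1}\otimes a$. Let $v=\sum c_aa\in\fm$. Applying the augmentation, we see that $\sum c_a=0$
and that $v^*=\sum c_aa^{-1}$ lies in $\fn$. If $u'$ is restricted to the augmentation ideal, the bilinear
map $(u,u')\mapsto u_{j'}u'_3e_3$ vanishes when either argument is in $\fn$, by (\ref{nuc}). Therefore
$\sum c_aa_{j'}^{-1}(a_3-1)e_3=0$, and (\ref{fun}) yields
$$(nv)_3e_\tau e_3=-\sum_jn_3\s_je_\tau\s_j(v^*)_{j'}e_3 .$$
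For $b\in K$, we have $((bv)^*)_{j'}=(v^*)_{j'}\mu_b^{-1}$ by (\ref{nuc}). Thus
$(nbv)_3e_\tau e_3=(nv)_3e_\tau e_3\mu_b^{-1}$ for all $n\in\fn$, $v\in\fm$, $b\in K$. Applying this to
$n\cdot bb'\cdot v$, and twice to $(nb')\cdot b\cdot v$, we find that
$$(nbb'v)_3e_\tau e_3=(nv)_3e_\tau e_3\mu_{b'}^{-1}\mu_b^{-1}=(nb'bv)_3e_\tau e_3 .$$
Consequently, every $n$ in the ideal $\fn'=\fn\,[\F_pK,\F_pK]\,\fm$ satisfies $n_3e_\tau e_3=0=n_3e_3$,
whence $n_3\s^\tau=n_3$. Taking $\tau=\s z$ with $z\in\M(G)$ gives $n_3z^2=n_3$. As $W$ is normal in $\G$,
the ideal $\cN$ of $R$ generated by all these $n_3$ satisfies $\cN(W-1)=0$.

{\it Step 4.} By (R), the algebra $\F_pK/\fm$ satisfies a multilinear identity depending only on $p$. Hence
so does $\F_pK/\fn'$. By (R) again, so does the image of $\F_p[C_1''C_2''C_3'']$ in $R/\cN$. The
$2$-generated relatively free algebra of the last identity has polynomial growth by Shirshov's height
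theorem, whereas the free Lie algebra grows exponentially. So this identity implies a nonzero
multihomogeneous Lie identity $\ell$ in two variables.

Choose $u,v\in\Phi'''$ such that the lowest terms of $u-1$ and $v-1$ are linearly independent Lie elements
of the same multidegree. These freely generate a free Lie algebra, so $f=\ell(u-1,v-1)$ is admissible.
Finally, $f(T_x,T_y)\in\cN$ by Step 1. \done

\section{Pro-$p$ groups with triality}

\begin{pro}\label{idp}
Let $(G,G_0)$ be a periodic pair, where $G$ is a pro-$p$ group. Suppose there are an admissible $f$ and an
integer $c$ such that $Vf(T_x,T_y)\fr^c=0$ for all $x,y\in M_0$ and all finite elementary abelian sections
$V$ of $G$ normal in $\G$. Then $G$ is finite.
\end{pro}

We first linearize $f$ in the usual way. Let $\tilde f$ have $d$ variables, and take
$z_1,\ldots,z_d\in M_0$. For $I\subseteq\{1,\ldots,d\}$, put $y_I=[\prod_{i\in I}z_i^\r,\s]\in M_0$. Write
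each $S$-conjugate $g$ of $z_i^{\pm1}$ in the word $T_{y_I}$ as $1+(g-1)$ and expand. This gives
$$T_{y_I}-1=\sum_{\varnothing\ne J\subseteq I}t_J,$$
where $t_J$ collects the products in which exactly the indices of $J$ occur. Each $t_J$ commutes with $\s$
and is independent of $I$, and $t_{\{i\}}=T_{z_i}-1$.

Substitute $T_{y_I}$ for $X$ and $T_{y_{I'}}$ for $Y$ in $f$, where $I$ and $I'$ run over the sets of
variables of $\tilde f$ that come from $X$ and from $Y$, respectively. The alternating sum of these values
is
\begin{equation}\label{lin}
\tilde f(T_{z_1}-1,\ldots,T_{z_d}-1)+\cdots .
\end{equation}
The dots denote a series of multiples of products $t_{J_1}\cdots t_{J_h}$ with $h\geqslant d$,
$\bigcup J_i=\{1,\ldots,d\}$, and $n=\sum|J_i|>d$.

In the next two lemmas, $G$ and $M$ stand for $G_0$ and $M_0$, and $F$ is the algebraic closure of $\F_p$.
The letter $R$ denotes the quotient of $R(G_0)$ by the ideal generated by all $f(T_x,T_y)$, with scalars
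extended to $F$.

For $p=2$, we choose a filtration whose graded algebra resembles the envelope of a Jordan pair. The use of
sandwiches in it is modelled on Zelmanov's treatment of absolute zero divisors.

\begin{lemma}\label{two}
If $p=2$, then some power of $\fr$ lies in $\bigcap_j\fr^j$.
\end{lemma}

\pf Let $\omega\in F$ be a primitive cube root of $1$, and let $\ve_0,\ve_1,\ve_2$ be the primitive
idempotents of $F\la\r\ra$, with $\r\ve_i=\omega^i\ve_i$. Then $\s\ve_1\s=\ve_2$ and
$\s\ve_0=\ve_0=\ve_0\s$ in $R$. The {\it entry} $r_{ij}=\ve_ir\ve_j$ of $r\in R$ is multiplied by
$\omega^{j-i}$ under conjugation by $\r$. Put $\eta=\ve_1+\ve_2$ and
$$R_0=R,\quad R_1=\fr,\quad R_2=\fr^2+\ve_0\fr\ve_0+\eta\fr\eta,\quad R_k=R_1R_{k-1}+R_2R_{k-2}.$$
This filtration by ideals is defined over $\F_2$, and $\fr^{2k}\subseteq R_{2k}\subseteq\fr^k$. It suffices
to show that the finitely generated algebra $A=\bigoplus R_k/R_{k+1}$ is finite-dimensional. In $A$, the
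entries $01,02,10,20$ occur only in odd degrees, and the other five only in even degrees.

Let $G_k=\{g\in G\mid g-1\in R_k\}$. For $g\in G_k$, let $\bar g\in A_k$ be the class of $g-1$. These
classes span an $S$-invariant graded Lie subalgebra $L$. By triality, $\s$ fixes every element of $L$ fixed
by $\r$.

{\it Step 1: the odd part.} The odd part of $L$ is $P\oplus P^\s$, where $P$ consists of the elements with
entries $10$ and $02$ only. For $a,b\in P$, put
$$a\dn=a_{10},\qquad a\up=a_{02}\s,\qquad D(a,b)=a\dn b\up\in U=\ve_1A\ve_1 .$$
Then $a=a\dn+a\up\s$, $\ a^\s=\s a\dn+a\up$, $\ ab=D(a,b)\s$, and
$$[a,b^\s]=D(a,b)+\s D(b,a)\s+a\up b\dn+b\up a\dn .$$
The last element is fixed by $\r$, hence by $\s$. So $D(a,b)=D(b,a)$ and $[P,P]=0$. For $x\in M\cap G_k$
with $k$ odd, we have $\bar x=x^++x^-$, where $x^+\in P$ and $x^-=(x^+)^\s$. The elements $x^+$ span $P$.
From $[x,x^\r]=1$ we get $[x^+,x^-]=0$. Hence $D$ is alternating, and $[\bar x,\bar y]=0$ for any two such
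elements $x,y$.

The letters $w,w'$ will denote elements of $M$ taken in degree $1$, and we write $w$ for $w^+$ inside $D$
and under arrows. Let $Q_w\in U$ be the class of $w_{12}\s$ in degree $2$. Since $\bar w^2=0$, we have
$w^2\in G_3$. The diagonal entries of degree $2$ in $ww^\r w^{\r^2}=1$ show that the diagonal part of $w-1$
has class $w^+w^-=w\up w\dn$. Together with $w^\s\equiv w\pmod{G_3}$, this shows that the even entries of
$w-1$ have class
$$Q_w\s+\s Q_w+w\up w\dn .$$
So $A$ is generated by $S$ and the elements $w^+$ and $Q_w$. Expanding $w.w'=w^{-\r}w'w^{-\r^2}$ and $w^2$
gives
\begin{equation}\label{pol}
(w.w')^+=w^++w'^+,\qquad Q_{w.w'}=Q_w+Q_{w'}+D(w,w'),
\end{equation}
\begin{equation}\label{sq}
s_w\dn=Q_ww\dn,\qquad s_w\up=w\up Q_w,\qquad\text{where }s_w=(w^2)^+\in A_3 .
\end{equation}
It follows that $U$ is generated by the $Q_w$. Also, any graded quotient of $A$ is finite-dimensional as
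soon as the image of $U$ in it is.

{\it Step 2: a locally nilpotent Lie algebra.} For $x\in M\cap G_{2k-1}$, let $\kappa_k(x)\in A_{2k}$ be
the class of $x_{12}\s$, so that $\kappa_1(w)=Q_w$. We have $x^2\in G_{2k+1}$ and
$(x-1)_{11}\in R_{2k+1}$. This was shown above for $k=1$. For $k\geqslant2$, it follows from
$xx^\r x^{\r^2}=1$ and $R_{4k-2}\subseteq R_{2k+1}$. In particular, $T_x\equiv x\pmod{G_{2k+1}}$.

Put $\nu(r)=r_{11}+r_{12}\s$. If $r$ commutes with $\s$, then $r(1+\s)\ve_1=(1+\s)\nu(r)$ and
$\ve_1(1+\s)r=\nu(r)(1+\s)$. So $\nu$ is a homomorphism on the centralizer of $\s$. The class of
$\nu(T_x-1)$ is $\kappa_k(x)$. As $T_x$ has $2$-power order and $(T_w-1)^2=T_{w^2}-1$, each $\kappa_k(x)$
is nilpotent and $Q_w^2=\kappa_2(w^2)$.

Now put $\theta(r)=\nu(r+r^\s)=\ve_1(1+\s)r(1+\s)\ve_1$. If $g\in G_2$ and $z=[g,\s]\in G_{2k-1}$, then
$\theta(g)=\nu(g(z-1))$ has class $\kappa_k(z)$. Let $x\in M\cap G_{2k-1}$ with $k\geqslant2$, and let
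$y\in M\cap G_{2l-1}$. Put $g=x^\r$ and $g'=[g,T_y]\in G_{2k+2l-2}$. Then
$\bar g'+\bar g'^\s=[\bar x,\bar y]=0$, so $z=[g',\s]\in G_{2k+2l-1}$. Moreover,
$$\nu(T_y)^{-1}\theta(g)\nu(T_y)-\theta(g)=\theta(g(g'-1))\equiv\theta(g')\pmod{R_{2k+2l+1}},$$
because $(g-1)(g'-1)\in R_{4k+2l-3}$. Therefore $[\kappa_k(x),\kappa_l(y)]=\kappa_{k+l}(z)$.

Thus the elements $\kappa_k(x)$ with $k\geqslant2$ form a set closed under commutators, and their span
$\cZ$ is normalized by all $Q_w$. Apply $\nu$ to (\ref{lin}) with $z_i\in G_{2k_i-1}$, $k_i\geqslant2$.
Then $\nu(t_J)$ has degree at least $\sum_{i\in J}(2k_i-1)$, and at least one more if $|J|=1$. An omitted
product has at least $2d-n$ factors with $|J|=1$. So its degree is at least
$$\textstyle\sum(2k_i-1)+3(n-d)+(2d-n)>\sum2k_i .$$
Hence $\cZ$ satisfies the identity $\tilde f$ and is locally nilpotent by Lemma \ref{alg}(i). Since $\cZ U$
is an ideal of $U$, Lemma \ref{alg}(iii) reduces our task to showing that $B=A/A\cZ A$ is
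finite-dimensional. In $B$, we have $Q_w^2=0$.

{\it Step 3: a quadratic operation.} Let $P'$ be the part of $P$ of degree at least $3$. For $a\in P'$, put
$$a*w=Q_w\s a^\s+w^+a^\s w^++a^\s Q_w\s .$$
We claim that $a*w\in P'$ in $B$. We may take $a=x^+$ with $x\in M\cap G_{2k-1}$, $k\geqslant2$. The map
$g\mapsto g-1$ embeds $G_{2k-1}/G_{2k+2}$ additively in $R/R_{2k+2}$. The $F$-span $E$ of its image is
invariant under conjugation by $\G$. Since everything is defined over $\F_2$, the elements of $E$ that lie
in $R_{2k+1}$ have their classes in $L$.

Let $\xi\in E$ be the sum of the entries $20,01,12$ of $x-1$. Let $\xi'\in E$ be the sum of the entries
$10,02,21$ of $w^{-1}\xi w$. The entry $21$ of $\xi'$ has class $[a^\s,w^-]=0$ in degree $2k$, so it lies
in $R_{2k+2}$ by parity. The other two lie in $R_{2k+1}$, and their sum has class
$a*w+[\kappa_k(x)\s,w^-]$. This proves the claim.

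From now on we work in $B$. We have $(a*w)\dn=Q_wa\dn+D(w,a)w\dn$ and $(a*w)\up=a\up Q_w+w\up D(a,w)$. The
equality $D(a*w,b)=D(b,a*w)$ therefore reads
\begin{equation}\label{qd}
[Q_w,D(a,b)]=[D(w,a),D(w,b)]\qquad(a\in P',\ b\in P).
\end{equation}
In particular, $Q_w$ commutes with $D(w,a)$.

{\it Step 4: sandwiches.} Consider the $S$-invariant Lie algebra $\cL=P'+P'^\s+[P',P^\s]$ and the elements
$E_w(\lambda)=1+\lambda w^++\lambda^2Q_w\s$, $\lambda\in F$, whose squares equal $1$. For $a\in P'$ and
$u=[a,b^\s]$, conjugation by $E_w(\lambda)$ acts as follows:
$$a\mapsto a,\qquad u\mapsto u+\lambda[u,w^+],\qquad a^\s\mapsto a^\s+\lambda[a^\s,w^+]+\lambda^2a*w .$$
Indeed, the remaining terms are $\lambda^2\big([D(w,a),D(w,b)]+[Q_w,D(a,b)]\big)\s$ for $u$ and
$\lambda^3[Q_w,D(w,a)]\s$ for $a^\s$. Both vanish by (\ref{qd}). So $\cL$ is normalized by the group
generated by $S$ and the $E_w(\lambda)$, and this group spans $B$. If $\cS$ is the span of the sandwiches
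of $\cL$, then $\cS B$ is an ideal. Since $F$ is infinite, $\cS$ is graded. By Lemma \ref{alg}, it remains
to show that $B/\cS B$ is finite-dimensional.

Let $s=s_w$. By (\ref{sq}), $s\up s\dn=0$, and so $D(a,s)D(s,b)=0$ for all $a,b\in P$. Now $s^2=0$,
$sPs=0$, and
$$sa^\s s=a\dn s\up s\dn+s\up s\dn a\up\s=0,\qquad s[a,b^\s]s=[D(s,a),D(s,b)]\s=0 .$$
Thus $s$ is a sandwich of $\cL$, and $Q_ww\dn=w\up Q_w=0$ in $B/\cS B$. There, $Q_w$ and $Q_{w'}$
annihilate $D(w,w')$ on both sides. By (\ref{pol}), the relation $Q_{w.w'}(w.w')\dn w\up=0$ becomes
$D(w,w')^2=0$, and then $Q_{w.w'}^2=0$ becomes $[Q_w,Q_{w'}]=0$. The image of $U$ is therefore generated by
finitely many commuting elements of square zero. \done

For $p=3$, we adjoin $\r$ to the group, as is done for loops of exponent $3$ in \cite[Lemma 3]{gz}. The
sandwich argument below is a graded form of the Bruck--Slaby theorem \cite[Chapter VIII]{bru}.

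\begin{lemma}\label{three}
If $p=3$ and $\fs$ is the ideal generated by $\fr$ and $\r-1$, then some power of $\fs$ lies in
$\bigcap_j\fs^j$.
\end{lemma}

\pf Put $A=\bigoplus\fs^k/\fs^{k+1}$, and define $G_k$, $\bar g$ and $L$ as before. Let $\delta\in A_1$ be
the class of $\r-1$; it normalizes $L$. Conjugation by $\s$ acts on $A_k$ as $(-1)^k$. The odd part $P$ of
$L$ is spanned by classes of elements of $M$. Put $e=(1-\s)/2$ and $D(a,b)=eab$ for $a,b\in P+F\delta$.
Those $D(a,b)$ that have degree $2$ generate $U=eAe$, and it suffices to show that $\dim U<\infty$.

The reflection $\tau=\s^\r$ inverts $M^\r$. So, for $y_i\in M^\r$, the element
$\tau'=\tau y_1\cdots y_ky_k\cdots y_1$ is conjugate to $\tau$ under $G$, and $e\tau'e=e\tau e$ by
(\ref{tl}). Take the alternating sum over all subsets of the $y_i$ and pass to the lowest term. With
$a\circ b=ab+ba$, we obtain
$$e\,\big(a_1\circ(a_2\circ\cdots(a_{k-1}\circ a_k))\big)\,e=0\qquad(a_i\in P).$$
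For $k=2$, this says that $D$ is alternating on $P$. For $k=4$, with $a_1=a_2=a$ and $a_3=a_4=b$, it then
gives $eab^2ae=0$, that is,
\begin{equation}\label{dsq}
D(a,b)^2=0\qquad(a,b\in P).
\end{equation}
The frame $\la\s,\tau y\ra$, $y\in M^\r$, gives $e(\r^2y-1)^2=0$. Hence $e\delta^2=0=e(\delta\circ a)$, and
$D$ is alternating on $P+F\delta$. In particular, $D(a,b)=-e[a,b]$.

It follows that commutation with a generator of $U$ acts on $D(P,P)$ through a linear map on the arguments,
by the Leibniz rule. The span $\cL$ of $D(P,P)$ is therefore a Lie algebra. Both $\cL$ and the span $\cS$
of all $D(x,y)D(x,z)$, with $x,y,z\in P$, are graded and normalized by the generators of $U$. Also,
$t=[[x,y],z]$ satisfies
\begin{equation}\label{plu}
D(t,x')=-D(x,y)D(z,x')-D(z,x)D(y,x')-D(y,z)D(x,x').
\end{equation}

Fix $x\in P$ and write $\theta_y=D(x,y)$. These elements anticommute by (\ref{dsq}), and (\ref{plu}) gives
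$\theta_t=\theta_y\theta_z$. Each $\theta_{y'}$ both commutes and anticommutes with $\theta_t$, so
$\theta_y\theta_z\theta_{y'}=0$. For $v\in\cL$, there are $x',t'\in P$ such that
$$\theta_tv\theta_t=\theta_t[v,\theta_t]=\theta_t\theta_{t'}+\theta_tD(t,x').$$
This vanishes by (\ref{plu}), because $D(y,z)$ anticommutes with $\theta_y$ and $\theta_z$. So $\cS$ is
spanned by sandwiches of $\cL$. Modulo $\cS U$, each $D(x,y)$ is a sandwich, since
$D(x,y)[v,D(x,y)]=D(x,y)\big(D(x',y)+D(x,y')\big)=0$. By Lemma \ref{alg}, it remains to consider $U/\cL U$.

This algebra is generated by finitely many elements $D(\bar x,\delta)$, where $x\in M\cap G_k$ and $k$ is
odd. The set of all such elements is closed under commutators, since
$[D(a,\delta),D(b,\delta)]=\pm D([a,[b,\delta]],\delta)$ modulo $\cL$. Each is nilpotent, being the class
of $e(T_x-1)$. Finally, apply (\ref{lin}) with $z_i\in G_{k_i}$. As $T_y-1=(y^\r-y^{\r^2})y^{-\r^2}$, the
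element $t_J$ has degree at least $1+\sum_{i\in J}k_i$. The omitted products thus have degree greater than
$\sum(k_i+1)$. So the span of our set satisfies $\tilde f$, and Lemma \ref{alg}(i) completes the proof.
\done

{\it Proof of Proposition \ref{idp}.} Now let $G_j$ be the Zassenhaus filtration of the pro-$p$ group $G$.
The restricted Lie algebra $L=\bigoplus G_j/G_{j+1}$ is generated by $L_1$ \cite{ddms}. We first show that
the ordinary Lie subalgebra $L^*$ generated by $L_1$ is nilpotent.

If $p\leqslant3$, Lemmas \ref{two} and \ref{three} give a $k$ such that $V\fr^{k+c}=0$ for all the sections
$V$. Taking $V=G_j/G_{2j}$ with $j>k+c$, we obtain $L^*_{j+k+c}=0$.

Let $p>3$. The space $N=[L^*,\s]$ is a Malcev algebra under $a*b=[a^\r-a^{\r^2},b]$, and it is generated by
its component of degree $1$ \cite[Section 3]{gsz}. Multiplication by a homogeneous element is nilpotent,
since it is induced by $T_x$ for some $x\in M_0$. If $\dim N<\infty$, then $S$ acts trivially on an ideal
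$L^*_{\geqslant j}$. This ideal centralizes $L_1=[L_1,S]$, and $L^*$ is nilpotent.

Suppose that $\dim N=\infty$. By Zorn's lemma, $N$ has an infinite-dimensional graded quotient $Q$ whose
nonzero graded ideals all have finite codimension. If $Q$ is not prime, then passing to leading terms gives
an abelian graded ideal of finite codimension. So $Q$ is solvable, and hence nilpotent by (F) and (Z), a
contradiction.

If $Q$ is prime and not Lie, then by (F) it spans the algebra of traceless elements of a Cayley algebra.
Multiplication by $a$ is nilpotent there only if $(a,a)=0$, and $(a*b,a*b)$ is a nonzero multiple of
$(a,b)^2-(a,a)(b,b)$. So the nondegenerate norm form vanishes on all pairs of homogeneous elements, which
is absurd.

Thus $Q$ is a prime Lie algebra. Apply (\ref{lin}) to $V=G_j/G_{2j}$, with $z_i\in G_{k_i}$ and $j$ large.
The omitted products raise the degree by more than $\sum k_i$. Hence, for homogeneous $a_i\in Q$, the space
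$[Q_j,\tilde f(a_1,\ldots,a_d)]$ is annihilated by any $c$ successive multiplications by elements of $Q_1$.
Nonzero ideals of $Q$ have zero centralizer, so $\tilde f$ is an identity of $Q$. Then $Q$ is nilpotent by
(Z), again a contradiction.

So $\dim L^*<\infty$ for every $p$. Put $\pi=\r$ if $p=2$, and $\pi=\s$ otherwise. Then
$C_G(\pi)\leqslant C_G(\s)$ by triality. Choose a homogeneous basis of $L^*$ consisting of elements fixed
by $\pi$ and of classes of elements of $M_0\cup M_0^\r$. The iterated $p$th powers of these elements span
$L$. Those of the first kind are fixed by $\pi$, and only finitely many of the second kind are nonzero.
Hence $C_L(\pi)$ has finite codimension. By coprime action, $|\M(G)|\leqslant|G:C_G(\pi)|<\infty$. Every
finite $S$-quotient of $G$ is now an image of $\D(\M(G))$, so $G$ is finite. \done

\begin{pro}\label{prop}
Let $(G,G_0)$ be a periodic pair, where $G$ is a pro-$p$ group. If $[K,\s]$ is open for every open
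$S$-normal subgroup $K$, then $G$ is finite.
\end{pro}

\pf Put $M=\M(G)$, and let $W_1$ be the closed subgroup generated by all $z^2$, $z\in M$. We claim that
$W_1$ is open. If $p$ is odd, then $W_1=[G,\s]$.

Let $p=2$, and put $P=W_1C_G(\s)$. Identify $x\in M$ with the reflection $x\s$. Then $y^\r$ and $y^{\r^2}$
act on $M$ as left and right multiplication by $y$, and the stabilizer of $1$ is $C_G(\s)$. The orbit
$\s^P$ is thus a block for the multiplication group of $M$. It is therefore a normal subloop $O$, with
$M/O$ profinite of order $|G:P|$. Since $\s^{z^2}=z^{-4}\s$, the exponent of $M/O$ divides $4$. Apply
Proposition \ref{idp} to the inverse limit of the Doro groups of the finite quotients of $M/O$, with the
admissible element $(X-1)^4$ and $c=0$. It shows that $M/O$ is finite. So $P$ contains an open $S$-normal
subgroup $K$. As $\s^K\subseteq\s^P=\s^{W_1}$, we have $[K,\s]\leqslant W_1$, and the claim follows.

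Let $W\leqslant W_1$ be open and $S$-normal. The augmentation ideal of $\F_p[G/W]$ is nilpotent, say of
index $c$. By Proposition \ref{kle}, applied to the finite quotients of $G$, the group $W$ acts trivially
on $Vf(T_x,T_y)R$ for each of our sections $V$. Hence $Vf(T_x,T_y)\fr^c=0$, and Proposition \ref{idp}
applies. \done

\section{Proof of the theorem}

In the next three lemmas, $(G,G_0)$ satisfies the hypotheses of Theorem \ref{main}. For an open $S$-normal
subgroup $K$, put $K^\circ=\bigcap_\tau[K,\tau]$, where $\tau$ runs over all reflections. Only finitely
many distinct subgroups occur here, so $K^\circ$ is open by Lemma \ref{open}. Let $G^2$ be the subgroup
generated by the squares, and put $K_1=(G^2)^\circ$ and $K_2=K_1^\circ$. By a {\it chief factor} we mean a
chief factor of a finite continuous quotient of $\G$ that is a section of $G$. Recall that $G$ has only
finitely many open subgroups of each index.

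\begin{lemma}\label{sets}
Let $\Omega$ be a finite continuous $\G$-set on which all orbits of all frames have length $1$ or $3$. Then
$K_1$ acts trivially on $\Omega$.
\end{lemma}

\pf Fix $\alpha\in\Omega$. Define $\chi(\tau)\in\F_2$ to be $0$ if the reflection $\tau$ fixes $\alpha$,
and $1$ otherwise. The values of $\chi$ on the three reflections of a frame add up to $0$. Thus
$\chi(\tau^{\tau'})=\chi(\tau)+\chi(\tau')$ if the colours of $\tau$ and $\tau'$ differ. If they agree, we
apply this to the other two reflections of a frame containing $\tau$ and get
$\chi(\tau^{\tau'})=\chi(\tau)$.

So $\chi(\tau^g)-\chi(\tau)$ depends only on $g$ and the colour of $\tau$, and it defines a homomorphism
$G\to\F_2$. Hence $G^2$ preserves $\chi$. Some $\tau\in S$ fixes $\alpha$, and then so does $[G^2,\tau]$.
\done

\begin{lemma}\label{nonab}
Some open subgroup of $G$ centralizes all nonabelian chief factors.
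\end{lemma}

\pf Let $V$ be such a factor, and let $\Omega$ be the set of its simple components. The product over an
orbit of a frame $S'$ is $S'$-simple. By the classification of $S$-simple groups (\cite{dor,lie}; see
\cite[Lemma 4]{gz}), the orbit has length $1$ or $3$. In the latter case, a reflection of $S'$ that
normalizes a component centralizes it. In particular, $K_1$ acts trivially on $\Omega$.

Let $|\Omega|>1$, and let a reflection $\tau$ normalize $X\in\Omega$. The reflections of the other two
colours generate $\G$, so one of them moves $X$. Hence $\tau$ centralizes $X$, and so does $[K_1,\tau]$.
Thus $K_2$ centralizes $V$.

Let $V$ be simple. Since $V$ is not central, $S$ acts on it nontrivially, and so $V\cong P\Omega_8^+(q)$.
By \cite[Theorem 3]{gz}, the loop $\M(G/C_G(V))$ lies between the Paige loop $M(q)$ and
$PGL(\mathbb O(q))$, where $\mathbb O(q)$ is the Cayley algebra over $\F_q$. It suffices to bound $q$.

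If $q$ is unbounded, lift the images of $x_1,\ldots,x_m$ to elements of norm $1$ in the Cayley algebras
over $\overline\F_q$. These lifts generate the algebras, so their products of bounded length span them. In
a nonprincipal ultraproduct, they generate a periodic loop $\Lambda$ that spans a Cayley algebra and is
defined over a finitely generated field. Traces of elements of $\Lambda$ have the form $\zeta+\zeta^{-1}$,
where $\zeta$ is a root of unity of degree at most $2$ over that field. So they take finitely many values.
The trace form is nondegenerate, and hence $\Lambda$ is finite. Its multiplication table then holds in
infinitely many of the factors, which bounds infinitely many $q$, a contradiction. \done

\begin{lemma}\label{ab}
There is an open subgroup of $G$ that induces an $r$-group of automorphisms on $O_r(G/C_G(V))$ for every
abelian chief factor $V$ and every prime $r\ne3$.
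\end{lemma}

\pf Let $V$ be a $p$-group. Then $O_p(G/C_G(V))=1$, so we may assume that $r\ne p$ and
$X=O_r(G/C_G(V))\ne1$. Replace $V$ by an irreducible constituent of $V\otimes\overline\F_p$; this does not
change $C_G(V)$. The element $\sum_{s\in S'}{\rm sgn}(s)s$ annihilates $V$ for every frame $S'$. This has
the following consequence.

\medskip
$(*)$ If a frame permutes the nonzero summands of a direct decomposition of $V$, then no orbit has length
$6$. In an orbit of length $3$, the reflection fixing a summand acts trivially on it.
\medskip

Let $C$ be a critical subgroup of $X$ \cite[Theorem 5.3.11]{gor}. Thus $C$ is characteristic, $E=C/Z$ is
elementary abelian for $Z=Z(C)$, and the $r'$-automorphisms of $X$ act faithfully on $C$. The group $\G$ is
transitive on the set $\Omega$ of characters of $Z$ that occur in $V$. If such a character is fixed by the
elements of order $3$ of a frame, then it is fixed by the whole frame, by triality and because $r\ne3$. By
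$(*)$ and Lemma \ref{sets}, $K_1$ acts trivially on $\Omega$. If $|\Omega|>1$, we see as in Lemma
\ref{nonab} that a reflection fixing a character acts trivially on its weight space, and that $K_2$
centralizes $V$.

So let $Z$ act by scalars. Commutation then defines a nondegenerate form on $E$. Suppose that
$y_1,\ldots,y_k\in\M(C)$ have independent images in $[E,\s]$ and that
$B=\la Z,y_1,y_1^\r,\ldots,y_k,y_k^\r\ra$ is abelian. Then $B/Z$ is a sum of $k$ copies of the
$2$-dimensional irreducible $S$-module. All $r^{2k}$ extensions to $B$ of the character of $Z$ are
conjugate under $C$, so they all occur in $V$. At most $r^k$ of them are fixed by a given reflection of
$S$, and at most one is fixed by $\r$. By $(*)$, $r^{2k}\leqslant3r^k+1$, and so $r^k\leqslant3$.

Any $y_1$ with nontrivial image gives such a group $B$ with $k=1$. If $\dim[E,\s]\geqslant4$, there is an
independent $y_2$ that commutes with $y_1$ and $y_1^\r$, and we get $k=2$. Therefore either $[E,\s]=1$, or
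$r=2$ and $\dim[E,\s]\leqslant3$. As $\G$ is generated by $m+2$ reflections,
$|[E,\G]|\leqslant2^{3(m+2)}$. The centralizer of $[E,\G]$ in $G$ thus has bounded index. It centralizes
$Z$, $[E,\G]$ and $E/[E,\G]$, so it induces an $r$-group on $C$, and hence on $X$. \done

{\it Proof of Theorem \ref{main}.} Let $K$ be an open $S$-normal subgroup contained in those of Lemmas
\ref{nonab} and \ref{ab}. Then $K$ is prosolvable. Write $\gamma(H)$ for the smallest closed normal
subgroup of $H$ with pronilpotent quotient. Recall that a finite solvable group is nilpotent if it induces
an $r$-group on its $O_r$ for every prime $r$.

If a chief factor $V$ is a $3$-group, then $O_3(G/C_G(V))=1$, so $K/C_K(V)$ is nilpotent. Hence $\gamma(K)$
centralizes all chief factors that are $3$-groups. For any abelian chief factor $V$, it therefore induces
an $r$-group on $O_r(G/C_G(V))$ for $r=3$ as well. Thus $\gamma(\gamma(K))$ centralizes all chief factors,
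and $\gamma(\gamma(\gamma(K)))=1$.

It remains to show that $\gamma(H)$ is open whenever $H$ is open and $S$-normal. By Lemma \ref{open},
$H/\gamma(H)$ involves only finitely many primes, and $[H,S]$ is open. Let $P$ be a Sylow subgroup of the
image of $[H,S]$ in $H/\gamma(H)$. It is a topologically finitely generated pro-$p$ group with $P=[P,S]$.
By the Burnside basis theorem, it is topologically generated by the images of finitely many elements of
$M_0$ and their $\r$-conjugates. So $P$ belongs to a periodic pair. The preimage in $[H,S]$ of an open
subgroup of $P$ contains an open $S$-normal subgroup of $G$. Hence $P$ satisfies the hypothesis of
Proposition \ref{prop}, by Lemma \ref{open}, and is finite. \done

{\it Proof of Theorems \ref{tha} and \ref{thb}.} Let a profinite Moufang loop $\overline M$ have a dense
periodic subloop $M_0$ generated by $x_1,\ldots,x_m$. Let $G$ be the inverse limit of the groups
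$\D(\overline M/N)$, where $N$ runs over the open normal subloops. Then $\M(G)=\overline M$, and the
elements $x_i,x_i^\r$ generate a subgroup $G_0$ such that $(G,G_0)$ is a periodic pair with $\M(G_0)=M_0$.

For Theorem \ref{tha}, let $M_0=M$ and let $\overline M$ be its profinite completion. Since $G$ is
infinite, one of the images in Theorem \ref{main} is not locally finite. This group is residually finite.
By Lemma \ref{quot}, it is a homomorphic image of $\M(K\cap G_0,S')$, which is a normal subloop of finite
index in the isotope $\M(G_0,S')$ of $M$.

For Theorem \ref{thb}, let $\overline M$ be the closure of a finitely generated subloop of the given loop.
By Lemma \ref{quot} and compactness, each $[K,S']/[K,\s]$ is a periodic profinite group. It is locally
finite by \cite{z_comp}, so $G$ is finite by Theorem \ref{main}. \done

\begin{corollary}\label{rbp}
For all $m$ and $n$, there are only finitely many finite $m$-generated Moufang loops of exponent $n$, up to
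isomorphism.
\end{corollary}

\pf They are all quotients of one $m$-generated subloop of their Cartesian product. This product is
periodic and profinite, so the subloop is finite by Theorem \ref{thb}. \done

\end{document}
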